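\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{fullpage,amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\renewcommand{\epsilon}{\varepsilon}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\K{\mathbb{K}}
\def\PP{\mathbb{P}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cP{\mathcal{P}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\con}{con}
\DeclareMathOperator{\im}{im}

\begin{document}

\title{Continuity points of the top Lyapunov exponent for random products of singular matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For independent products of arbitrary real $d\times d$ matrices with a compactly supported law, we determine the points of continuity of the top Lyapunov exponent. They are the laws whose exponent is $-\infty$ and the laws whose support has a dominated splitting of some index.
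This extends the theorem of Avila, Eskin and Viana from invertible to arbitrary matrices, and the proof does not use that theorem.
Along the way we show that a compact set of matrices is either dominated or arbitrarily close to a set with a vanishing product.
\end{abstract}

\maketitle

\section{Introduction}
Let $g_0,g_1,\ldots$ be independent random matrices in $\R^{d\times d}$ with a common compactly supported law $\mu$. By the theorem of Furstenberg and Kesten~\cite{FK60}, the limit
\[
\lambda_1(\mu)=\lim_{n\to\infty}\frac1n\log\lVert g_{n-1}\cdots g_0\rVert\in[-\infty,\infty)
\]
exists and is constant almost surely. It is called the \emph{top Lyapunov exponent}. The other singular values of the product give, in the same way, the exponents $\lambda_2(\mu)\ge\cdots\ge\lambda_d(\mu)$.

How these numbers depend on $\mu$ is one of the basic questions of the theory. Let $\cP$ be the set of compactly supported probability measures on $\R^{d\times d}$. We write $\mu_m\to\mu$ if the measures converge weakly and their supports converge in the Hausdorff distance. An example of Kifer~\cite{Kifer} shows that the second requirement cannot be dropped. Being an infimum of continuous functions, $\lambda_1\colon\cP\to[-\infty,\infty)$ is upper semicontinuous.

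For invertible matrices, continuity was proved under an irreducibility assumption by Furstenberg and Kifer~\cite{FK83} and by Hennion~\cite{Hennion}. Bocker-Neto and Viana~\cite{BV} removed this assumption for $d=2$, and Avila, Eskin and Viana did so in every dimension.
\begin{theorem}[\cite{AEV}]\label{tAEV}
The functions $\lambda_1,\ldots,\lambda_d$ are continuous on the set of measures in $\cP$ that are supported in $GL(d,\R)$.
\end{theorem}
Moduli of continuity in the invertible case are the subject of several recent papers, among them~\cite{Barrientos,BSTV,LV}.

Theorem~\ref{tAEV} is false for singular matrices. If $\mu$ gives equal mass to a projection of rank one and to a rotation of the plane, then $\lambda_1$ is finite for almost every angle and equals $-\infty$ for a dense set of angles (see the introduction of~\cite{AEV}). The problem is therefore to decide \emph{which} measures are points of continuity. So far this has been done in special cases.
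Ruelle~\cite{RuelleA} proved analyticity in the presence of a strictly invariant cone.
Duarte and Freijo~\cite{DF} treated finitely many matrices of one fixed rank under irreducibility assumptions, and left the reducible cases open.
Duarte and Graxinha~\cite{DG} obtained H\"older continuity assuming quasi-irreducibility, $\lambda_1>\lambda_2$, and a negative moment condition which excludes singular atoms.
Finally, Duarte, Dur\~aes, Graxinha and Klein~\cite{DDGK} considered tuples of $2\times2$ matrices of nonnegative determinant with a singular and an invertible component. They showed that such a tuple is either projectively uniformly hyperbolic or a limit of tuples with $\lambda_1=-\infty$. This resembles the dichotomy of Ma\~n\'e, Bochi and Viana~\cite{Bochi,BochiViana} for continuous cocycles.

In this paper we solve the problem for the top exponent, in every dimension and for all of $\cP$. Our main result, Theorem~\ref{main}, states that
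\begin{quote}
\emph{$\lambda_1$ is continuous at $\mu\in\cP$ if and only if either $\lambda_1(\mu)=-\infty$, or $\supp\mu$ has a dominated splitting of some index $j\in\{1,\ldots,d\}$.}
\end{quote}
Domination of index $d$ just means invertibility, so Theorem~\ref{tAEV} follows by taking exterior powers. For $1<j<d$ the cocycle is invertible on the dominating bundle, but there it depends on the whole past. It is thus no longer a product of independent matrices, and Theorem~\ref{tAEV} does not apply to it. We assume no irreducibility, no simplicity of $\lambda_1$ and no bunching.

The necessity of domination comes from Theorem~\ref{dich}, which says that a compact set of matrices is dominated exactly when no nearby set has a vanishing product. This may be of interest in itself, since for singular matrices the usual definitions of domination are not equivalent; see Bochi and Morris~\cite[Section~7.1]{BM}.

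Most of the work goes into sufficiency. As in~\cite{FK83,AEV}, the danger is that a perturbed random walk stays for a long time near a subspace on which vectors grow too slowly. In~\cite{AEV} this is excluded by Margulis functions and an induction on dimension. Our induction is on time scales instead. To each scale we attach the subspace of vectors that are slow at that scale. We prove that no growth is lost as long as this subspace remains almost invariant, nor when it ceases to be so, and that afterwards its dimension drops. Singular matrices cause a particular difficulty here: a vector may leave the subspace and return to it, so that invariance is destroyed by long words and not by single matrices. We deal with this by locating the last time at which such a word begins.

Two limitations should be noted. The perturbations that produce discontinuity add atoms to $\mu$, so that this half of our theorem does not contain the result of~\cite{DDGK}, where the number of matrices is fixed. Also, we obtain the lower exponents only when the corresponding exterior powers are dominated. This is enough to settle the reducible cases left open in~\cite{DF}, as we show in the last section.

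\section{Dominated splittings for sets of singular matrices}
For a sequence of matrices $(g_t)$ and $a\le b$ we write $A(a,b)=g_{b-1}\cdots g_a$, with $A(a,a)=I$. The product of a finite word $w$ is denoted by $A_w$. Norms are Euclidean, and $\con(B|E)=\min\{\lVert Bv\rVert: v\in E,\ \lVert v\rVert=1\}$.

A nonempty compact set $K\subset\R^{d\times d}$ is \emph{$j$-dominated}, where $1\le j\le d$, if there are $C\ge1$ and $\theta\in(0,1)$ with the following property. For every $(g_t)\in K^\Z$ there are decompositions $\R^d=E_t\oplus F_t$ with $\dim E_t=j$ such that:
\begin{enumerate}
\item[(D1)] $g_tE_t=E_{t+1}$ and $g_tF_t\subset F_{t+1}$;
\item[(D2)] the projections associated with $E_t\oplus F_t$ have norm at most $C$, and $\con(g_t|E_t)\ge C^{-1}$;
\item[(D3)] $\lVert A(a,b)|F_a\rVert\le C\theta^{b-a}\con(A(a,b)|E_a)$ for $a\le b$.
\end{enumerate}
We say that $K$ is \emph{dominated} if it is $j$-dominated for some $j$. Observe that $A(a,b)$ sends the graph of a linear map $\Gamma\colon E_a\to F_a$ to the graph of a map $\Gamma'\colon E_b\to F_b$, where
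\begin{equation}\label{graph}
\Gamma'=A(a,b)\,\Gamma\,(A(a,b)|E_a)^{-1}\quad\text{and so}\quad\lVert\Gamma'\rVert\le C\theta^{b-a}\lVert\Gamma\rVert.
\end{equation}
The first lemma is standard. Since inverses are not available, the spaces $F_t$ are handled through the adjoint cocycle, as in~\cite{DrF}.

\begin{lemma}\label{open}
Let $K$ be $j$-dominated. Then $E_0$ is a continuous function of $(g_t)_{t<0}$ and $F_0$ is a continuous function of $(g_t)_{t\ge0}$. Moreover, some compact neighbourhood of $K$ is $j$-dominated.
\end{lemma}
\begin{proof}
By (D2) and (D3), a product of length $n$ has singular values $\sigma_j>0$ and $\sigma_{j+1}\le C^2\theta^n\sigma_j$. The first $j$ left singular vectors of $A(-n,0)$ lie within $C^2\theta^n$ of $E_0$. Hence $E_0$ is a uniform limit of continuous functions of $g_{-n},\ldots,g_{-1}$. The same argument for $A(0,n)^T$ applies to $F_0^\perp$.

Now let $(g_t')$ be uniformly $\epsilon$-close to $(g_t)\in K^\Z$, and cut both sequences into blocks of a large fixed length $L$. By~\eqref{graph}, each unperturbed block contracts the graphs with $\lVert\Gamma\rVert\le1$ by a factor $1/4$. By (D2), the action of the perturbed block on these graphs is uniformly $C^1$-close to the unperturbed one when $\epsilon$ is small. So the perturbed blocks preserve a sequence of $j$-planes $E'_{kL}$ close to $E_{kL}$.

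The transposed blocks, in reverse order, have the dominated splitting $F^\perp\oplus E^\perp$. Their perturbations therefore preserve planes close to $F_{kL}^\perp$, and we let $F'_{kL}$ be the orthogonal complements of these planes. At the remaining times we push $E'$ forward and pull $F'$ back. The resulting spaces are close to $E_t$ and $F_t$ and satisfy (D1) and (D2). Each perturbed block $B$ satisfies $\lVert B|F'\rVert\le\frac12\con(B|E')$, which gives (D3).
\end{proof}

For a $j$-dominated set $K$, let $\cE$ and $\cF$ be the compact sets of all the spaces $E_0$ and $F_0$, respectively. Any past can be joined to any future, so every $E\in\cE$ is complementary to every $F\in\cF$. For $g\in K$ we have $gE\in\cE$ and $g^{-1}F\in\cF$, where $g^{-1}F$ is the preimage. A subspace $U$ is \emph{invariant} if $gU\subset U$ for all $g\in K$. For such $U$ we set
\[
Z(U)=\bigcup_{F\in\cF}(U+F).
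\]

\begin{lemma}\label{inv}
Let $U$ be invariant. Then $U=(U\cap E)\oplus(U\cap F)$ for all $E\in\cE$ and $F\in\cF$, and the dimensions of the two summands do not depend on $E$ and $F$. The set $Z(U)$ is closed, $Z(U)\cap E=U\cap E$, and every $g\in K$ maps $\R^d\setminus Z(U)$ into itself.
\end{lemma}
\begin{proof}
Let $k(F)$ be the dimension of the image of $U$ in $\R^d/F$. This function is lower semicontinuous on $\cF$. Each $g\in K$ induces an isomorphism $\R^d/g^{-1}F\to\R^d/F$ that maps the image of $U$ into the image of $U$. Thus $k(g^{-1}F)\le k(F)$. Given $F,F'\in\cF$, take a sequence with $F_0=F$. Lemma~\ref{open} gives $A(0,n)^{-1}F'\to F$, so $k(F)\le k(F')$. Hence $k(F)$ is a constant $k$.

By compactness, the orthogonal complement $X(F)$ of $U\cap F$ in $U$ makes an angle with $F$ that is bounded below. Take a sequence with $E_0=E$. By (D3), the $k$-dimensional spaces $A(-n,0)X(F_{-n})\subset U$ accumulate only on subspaces of $E$. So $\dim(U\cap E)\ge k$, which proves the decomposition.

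It follows that $U+F=(U\cap E)\oplus F$. This space varies continuously with $F$, so $Z(U)$ is closed and $Z(U)\cap E=U\cap E$. Finally, the isomorphism above maps the image of $U$ onto the image of $U$. Therefore $gy\in U+F$ implies $y\in U+g^{-1}F$.
\end{proof}

We now characterise domination. Let $K_\epsilon$ denote the closed $\epsilon$-neighbourhood of $K$. The use of small shears along an orbit in Step~2 below goes back to Ma\~n\'e~\cite{Mane}.

\begin{theorem}\label{dich}
A nonempty compact set $K\subset\R^{d\times d}$ is dominated if and only if there is $\epsilon>0$ such that no finite product of elements of $K_\epsilon$ is zero.
\end{theorem}
\begin{proof}
Necessity follows from Lemma~\ref{open}. We prove sufficiency.

\textsl{Step 1 -- Construction of the splitting:}
The least rank of a product of elements of $K_\epsilon$ is monotone in $\epsilon$. So we can choose $\epsilon$ such that this rank has the same value $j\ge1$ for $K_\epsilon$ and $K_{2\epsilon}$. If $j=d$, then $K\subset GL(d,\R)$ and we are done. Assume $j<d$, and call a product of elements of $K_\epsilon$ \emph{minimal} if it has rank $j$. Choose $\delta\in(0,1)$ with $\delta\lVert g\rVert\le\epsilon$ for all $g\in K_\epsilon$.

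Let $B$ and $B'$ be minimal and let $v\in\im B$ be a unit vector. We claim that
\begin{equation}\label{trans}
\dist(v,\ker B')\ge\delta\quad\text{and}\quad\lVert gv\rVert\ge\epsilon\quad\text{for $g\in K$.}
\end{equation}
If the first inequality fails, there is $Q$ with $\lVert Q-I\rVert\le\delta$ and $Qv\in\ker B'$. Absorbing $Q$ into the leftmost factor of $B$, we see that $B'QB$ is a product of elements of $K_{2\epsilon}$ of rank less than $j$, which is impossible. If the second fails, then $g'=g-(gv)v^T$ belongs to $K_\epsilon$, and $g'B$ has rank less than $j$.

Fix a minimal $B$ and a word $g_0,\ldots,g_{n-1}$ in $K$. Put
\[
E_t=\im(A(0,t)B)\quad\text{and}\quad F_t=\ker(BA(t,n)).
\]
Both products are minimal. By~\eqref{trans}, these spaces are complementary, the projection onto $E_t$ along $F_t$ has norm at most $\delta^{-1}$, and (D1) and (D2) hold with constants independent of the word.

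\textsl{Step 2 -- Exponential gap:}
Let $\alpha(a,b)=\lVert A(a,b)|F_a\rVert/\con(A(a,b)|E_a)$. Fix $b\le n$. For $1\le t\le b$ take linear maps $\Delta_t\colon E_t\to F_t$ of norm at most $\delta^2$, and extend them by zero on $F_t$. The matrices $g_{t-1}'=(I+\Delta_t)g_{t-1}$ lie in $K_\epsilon$, so $g'_{b-1}\cdots g'_0B$ is minimal. Its image is the graph of
\[
\Gamma=\sum_{t=1}^b\Gamma_t,\qquad\Gamma_t=A(t,b)\,\Delta_t\,(A(t,b)|E_t)^{-1},
\]
and~\eqref{trans} gives $\lVert\Gamma\rVert\le2/\delta$.

We may choose $\Delta_t$ of rank one so that $\lVert\Gamma_t\rVert=\delta^2\alpha(t,b)$, and we are free to change the sign of each $\Delta_t$. Choosing the signs separately for each matrix entry of $\Gamma$, we obtain
\[
\sum_{t=1}^b\alpha(t,b)\le C_1:=2d^2\delta^{-3}.
\]
For $1\le a<t\le b$ it follows that $\alpha(a,b)\le\alpha(a,t)\alpha(t,b)\le C_1\alpha(t,b)$. Summing over $t$ gives $(b-a)\alpha(a,b)\le C_1^2$. Since $\alpha$ is submultiplicative, (D3) holds for $a\ge1$ with constants independent of the word. For a two-sided sequence we apply this to the words $g_{-n},\ldots,g_{n-1}$ and pass to a limit along a diagonal subsequence.
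\end{proof}

\section{Growth estimates near a dominated measure}\label{sec3}
From now until the proof of Theorem~\ref{main} we fix $\mu_m\to\mu$ in $\cP$, with $K=\supp\mu$ being $j$-dominated. By (D2), $\lambda_1(\mu)$ is finite. After multiplying all matrices by a constant we may assume that
\[
\lambda_1(\mu)=0.
\]
We may also assume that all the supports lie in a $j$-dominated compact neighbourhood $K'$ of $K$. The constants $C$ and $\theta$ now refer to $K'$, whereas $\cE$, $\cF$ and invariance refer to $K$. Fix $R\ge2C$ such that $\lVert g\rVert\le R$ on $K'$.

To avoid repeated passage to subsequences, we fix a nonprincipal ultrafilter on $\N$. All limits in $m$ are taken along it, and \emph{for most $m$} means for all $m$ in some member of it. The index $m$ is usually suppressed. We write $\PP_m$ for the probability under which the $g_t$ are independent with law $\mu_m$, and $\PP=\lim_m\PP_m$. An event holds \emph{with high probability} (w.h.p.) if its $\PP$-probability is $1$.

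A \emph{scale} is a sequence $n=(n_m)$ of positive integers with limit $\infty$. We write $s\ll n$ if $\lim s_m/n_m=0$, and $s=O(n)$ if this limit is finite. Times such as $\epsilon n$ are rounded down. We use two elementary principles.
\begin{itemize}
\item An estimate that holds for all sequences of choices holds uniformly for most $m$. Indeed, one can make a worst choice for each $m$.
\item If for each $i\in\N$ a statement $(*_i)$ holds for most $m$, then there is $i(m)\to\infty$ such that $(*_{i(m)})$ holds for most $m$.
\end{itemize}

A sequence $G$ of $j$-planes is \emph{admissible} if its limit belongs to $\cE$.

\begin{lemma}\label{adm}
Let $G$ be admissible and let $w=(w_m)$ be words in $\supp\mu_m$ of arbitrary lengths. Then $A_wG$ is admissible. In particular, for most $m$ we have $\con(g|A_wG)\ge R^{-1}$ for all such words $w$ and all $g\in\supp\mu_m$.
\end{lemma}
\begin{proof}
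Let $E=\lim G$. Take a past in $K$ that determines $E$, follow it by $w$, and continue arbitrarily in $K$. This sequence is uniformly $o(1)$-close to a sequence in $K$. By Lemma~\ref{open} for $K'$ and uniform continuity, its spaces $E_t$ and $F_t$ are uniformly $o(1)$-close to $\cE$ and $\cF$. The plane $G$ is the graph over $E$ of a map of norm $o(1)$. By~\eqref{graph}, the same is true of $A_wG$ over $A_wE$. The last claim follows from (D2).
\end{proof}

Following Furstenberg and Kifer~\cite{FK83}, consider the subspace
\[
S=\Big\{v\in\R^d:\ \limsup_{n\to\infty}\frac1n\log\lVert A(0,n)v\rVert<0\quad\mu^{\N}\text{-almost surely}\Big\}.
\]
By Fubini's theorem $gS\subset S$ for $\mu$-almost every $g$, so $S$ is invariant. The top exponent of the restriction to $S$ is less than $-\gamma$ for some $\gamma\in(0,1]$, which we fix. Put $Z=Z(S)$.

By (D2) and (D3), $\lVert A(0,n)\rVert$ is comparable to $\lVert A(0,n)|E\rVert$ for $E\in\cE$. Hence $E\not\subset S$, and so $Z\neq\R^d$. We say that $v$ is \emph{$\rho$-close to $S$} if $\dist(v,S)\le\rho\lVert v\rVert$.

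\begin{lemma}\label{occ}
For every $\delta>0$ there are $\rho>0$ and a compact set $Q\subset\R^d\setminus Z$ of unit vectors such that the following hold for every scale $n$.
\begin{enumerate}
\item W.h.p., for all $0\le a\le b\le n$ and all $v\in\R^d$,
\[
\lVert A(a,b)v\rVert\le\lVert v\rVert\exp\big(\delta n-\gamma\,\#\{t\in[a,b):A(a,t)v\text{ is $\rho$-close to }S\}\big).
\]
In particular, $\lVert A(a,b)\rVert\le e^{\delta n}$.
\item If $y_m\to y\notin Z$ and $x_t=A(0,t)y_m$, then w.h.p., for all $b\le n$,
\[
\lVert x_b\rVert\le\exp\big(2\delta n-\gamma\,\#\{t<b:x_t/\lVert x_t\rVert\notin Q\}\big).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\chi\colon[0,\infty)\to[0,1]$ be continuous, equal to $0$ on $[0,1/4]$ and to $1$ on $[1/2,\infty)$. For $L\in\N$ put
\[
\varphi(B)=\log^+\lVert B\rVert+\gamma L\,\chi(e^{\gamma L}\lVert B|S\rVert).
\]
By bounded convergence we can fix $L$ such that the $\mu^\N$-expectation of $\varphi(A(0,L))$ is less than $\delta L/2$. Set $\rho=e^{-\gamma L}R^{-L}/2$.

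Let $B$ be a product of length $L$. Always $\lVert Bv\rVert\le e^{\varphi(B)}\lVert v\rVert$. If $v$ is $\rho$-close to $S$, then $\lVert Bv\rVert\le e^{\varphi(B)-\gamma L}\lVert v\rVert$. Indeed, either $\chi=1$, or $\lVert B|S\rVert\le e^{-\gamma L}/2$ and then $\lVert Bv\rVert\le e^{-\gamma L}\lVert v\rVert$.

Cut $[a,b)$ at the times in one residue class modulo $L$, multiply these inequalities, and take the geometric mean over the $L$ classes. This gives (1) with $\delta n$ replaced by
\[
\frac1L\sum_{t<n}\varphi(A(t,t+L))+O(L).
\]
The summands are bounded, and independent when they are $L$ apart. Their $\PP_m$-expectation converges to the $\mu^\N$-expectation. By Chebyshev's inequality the displayed quantity is at most $\delta n$ w.h.p.

For (2), note that $y$ lies in no $F\in\cF$. By (D3) and the proof of Lemma~\ref{adm}, $x_t\ne0$, and $x_t/\lVert x_t\rVert$ is within $O(\theta^t)+o(1)$ of $\bigcup_{E\in\cE}E$. The unit vectors of this union at distance at least $\rho/2$ from $S$ form a compact set, which is disjoint from $Z$ by Lemma~\ref{inv}. Let $Q$ be a small compact neighbourhood of it in the unit sphere. Apart from boundedly many $t$, if $x_t/\lVert x_t\rVert\notin Q$ then $x_t$ is $\rho$-close to $S$. Now apply (1).
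\end{proof}

We call a scale $n$ \emph{regular} if, whenever $y_m\to y\notin Z$ and $c>0$,
\[
\lVert A(0,n)y_m\rVert\ge e^{-cn}\quad\text{w.h.p.}
\]
The estimate is then uniform over initial vectors in any compact subset of $\R^d\setminus Z$. Our aim is to show that all sufficiently large scales are regular.

\begin{lemma}\label{mult}
If $n$ is regular, then so is every scale $n'$ with $n'=O(n)$ and $n=O(n')$.
\end{lemma}
\begin{proof}
For $n'\le n$ this follows from the bound on $\lVert A(n',n)\rVert$ in Lemma~\ref{occ}(1). So it suffices to show that $3n/2$ is regular. Take a small $\delta>0$, and let $Q$ and $x_t$ be as in Lemma~\ref{occ}.

W.h.p.\ $\lVert x_n\rVert\ge e^{-\delta n}$. Then $\lVert x_t\rVert\ge e^{-2\delta n}$ for all $t\le n$, and $x_t/\lVert x_t\rVert\in Q$ for some $t\in[n/2,n]$. The first such $t$ is a stopping time. By the Markov property and uniformity over $Q$, w.h.p.\ $\lVert x_{t+n}\rVert\ge e^{-3\delta n}$. Lemma~\ref{occ}(1) at scale $2n$ now gives $\lVert x_{3n/2}\rVert\ge e^{-5\delta n}$ w.h.p.
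\end{proof}

\section{The slow subspace at a given scale}
Fix a scale $s$. The real sequences $(a_m)$ with $\lim s^{-1}\log^+\lvert a_m\rvert=0$ form a ring. Those with $\lim s^{-1}\log\lvert a_m\rvert<0$ are called \emph{negligible}. They form an ideal, and the quotient $\K$ is a field. (This is the residue field of Robinson's valued field~\cite{LR}.)

Every bounded sequence of vectors defines an element of $\K^d$. By the Gram--Schmidt process, every $\K$-subspace of $\K^d$ has a basis that comes from a sequence of orthonormal families. It is therefore \emph{represented} by a sequence $W=(W_m)$ of subspaces of $\R^d$. Two sequences represent the same $\K$-subspace exactly when the distance between their orthogonal projections is negligible. In that case they have the same limit, which we denote by $W_\infty$. Throughout, $\Pi$ is the orthogonal projection onto $W^\perp$.

For $0<\epsilon\le1$ and $y\in\K^d$ define
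\[
\pi_\epsilon(y)=\inf_{c>0}\PP\big(\lVert A(0,\epsilon s)y\rVert>e^{-cs}\big).
\]
By Lemma~\ref{occ}(1) this does not depend on the sequence representing $y$. For the same reason, for $a\in\K$ and $\epsilon'\le\epsilon$,
\begin{equation}\label{sub}
\pi_\epsilon(ay)\le\pi_\epsilon(y),\qquad\pi_\epsilon(y+y')\le\pi_\epsilon(y)+\pi_\epsilon(y'),\qquad\pi_\epsilon(y)\le\pi_{\epsilon'}(y).
\end{equation}
The \emph{slow subspace at scale $s$} is
\[
V(s)=\{y\in\K^d:\pi_\epsilon(y)=0\text{ for all }\epsilon\}.
\]
The important point in the next lemma is that $p$ does not depend on $c$.

\begin{lemma}\label{slow}
There is $p\in(0,1]$ such that every sequence $W$ representing $V(s)$ has the following properties.
\begin{enumerate}
\item For each $c>0$ and most $m$, every unit vector $z\in W^\perp$ satisfies
\[
\PP_m\big(\lVert A(0,ps)z\rVert>e^{-cs}\big)\ge p.
\]
\item For each $\eta>0$ there is $c>0$ such that
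\[
\PP\big(\lVert\Pi A(0,t)|W\rVert>e^{-cs}\text{ for some }t\le ps\big)\le\eta.
\]
\item $W_\infty$ is invariant.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $V_\epsilon$ be the $\K$-span of $\{y:\pi_\epsilon(y)\le\epsilon\}$. By~\eqref{sub}, these spaces decrease as $\epsilon$ decreases. So there is $p>0$ such that $V_\epsilon=V_p$ for all $\epsilon\le p$. If $y\in V_p$, then $y$ is a combination of at most $d$ generators of $V_\epsilon$, and hence $\pi_\epsilon(y)\le d\epsilon$ for all $\epsilon\le p$. Monotonicity in $\epsilon$ gives $y\in V(s)$. Thus $\pi_p(y)>p$ for every $y\notin V(s)$. Applying this to a worst choice of $z$ proves (1).

For (2), let $\eta'=\min\{p/4,\eta p/2\}$. By the definition of $V(s)$ there is $c>0$ with
\begin{equation}\label{kill}
\PP\big(\lVert A(0,ps)|W\rVert>e^{-8cs}\big)\le\eta'.
\end{equation}
Let $\tau$ be the first $t$ with $\lVert\Pi A(0,t)|W\rVert>e^{-cs}$. On $\{\tau\le ps\}$ choose a unit vector $y\in W$, as a function of $g_0,\ldots,g_{\tau-1}$, such that
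\[
A(0,\tau)y=w+z,\qquad w\in W,\quad z\in W^\perp,\quad\lVert z\rVert>e^{-cs}.
\]
Put $B=A(\tau,\tau+ps)$. By (1) and~\eqref{kill}, with conditional probability at least $p-2\eta'\ge p/2$ we have both $\lVert Bz\rVert>e^{-2cs}$ and $\lVert B|W\rVert\le e^{-8cs}$. W.h.p.\ all subproducts of the first $2ps$ matrices have norm at most $e^{cs}$. On the intersection of these events,
\[
e^{cs}\lVert A(0,ps)|W\rVert\ge\lVert B(w+z)\rVert\ge e^{-2cs}-e^{-7cs},
\]
so the event in~\eqref{kill} occurs. Hence $\frac p2\,\PP(\tau\le ps)\le\eta'$, which proves (2).

Taking $t=1$ in (2), we see that $\lVert\Pi g_0|W\rVert\to0$ in probability. By weak convergence, $gW_\infty\subset W_\infty$ for $\mu$-almost every $g$, and so for every $g\in K$.
\end{proof}

We call the scale $s$ \emph{good} if $W_\infty\subset S$ for the sequences $W$ representing $V(s)$.

\begin{lemma}\label{good}
\leavevmode
\begin{enumerate}
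\item Good scales exist.
\item Every regular scale is good.
\item Let $s\ll s'$, let $s'$ be good, and let $W'$ represent $V(s')$. Then every sequence of unit vectors in $W'$ defines an element of $V(s)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We use the multiplicative ergodic theorem in the form given in~\cite{RuelleE}, which allows singular matrices. It says that, $\mu^\N$-almost surely, $(A(0,n)^TA(0,n))^{1/2n}$ converges to a matrix with largest eigenvalue $e^{\lambda_1(\mu)}=1$, and that the vectors with negative exponent form the orthogonal complement $H$ of the corresponding eigenspace. In particular, if $y\notin H$, then $n^{-1}\log\lVert A(0,n)y'\rVert\to0$ uniformly for $y'$ near $y$. For $y\notin S$ the event $y\notin H$ has some probability $q(y)>0$.

Choose $s_m\to\infty$ so slowly that the laws of $A(0,s_m)$ under $\mu_m^\N$ and $\mu^\N$ are within Prokhorov distance $e^{-s_m}$. If $y_m\to y\notin S$, then $\pi_1((y_m))\ge q(y)>0$. So $y\notin W_\infty$.

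(2) Fix $E\in\cE$ and suppose that $s$ is not good. By Lemma~\ref{inv}, $W_\infty=(W_\infty\cap E)\oplus(W_\infty\cap F_0)$ for every future in $K$. Vectors in $F_0$ have negative exponent almost surely, by (D3). So $W_\infty\not\subset S$ forces the existence of $y\in(W_\infty\cap E)\setminus S$, and then $y\notin Z$. Vectors $y_m\in W_m$ converging to $y$ satisfy $\pi_1((y_m))=0$. Hence $s$ is not regular.

(3) Let $y\in W'$ be a unit vector and let $\epsilon,\eta\in(0,1]$. Apply Lemma~\ref{occ}(1) at scale $s$ with $\delta=\gamma\epsilon/2$. By Lemma~\ref{slow}(2) at scale $s'$, there is $c>0$ such that, with $\PP$-probability at least $1-\eta$,
\[
\dist(A(0,t)y,W')\le e^{-cs'}\quad\text{for all }t\le s.
\]
On this event there are two possibilities. If $\lVert A(0,t)y\rVert\le e^{-s}$ for some $t\le\epsilon s$, then w.h.p.\ $\lVert A(0,\epsilon s)y\rVert\le e^{-s/2}$. Otherwise, since $W'_\infty\subset S$ and $s\ll s'$, all the vectors $A(0,t)y$ with $t\le\epsilon s$ are $\rho$-close to $S$. Then w.h.p.\ $\lVert A(0,\epsilon s)y\rVert\le e^{-\gamma\epsilon s/3}$. Thus $\pi_\epsilon(y)\le\eta$ at scale $s$, and $\eta$ was arbitrary.
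\end{proof}

\section{Continuity of the top Lyapunov exponent}
We first record a deterministic estimate. It says that, as long as the dominating part of $W$ is mapped almost into $W$, the action transverse to $W$ behaves like an invertible one.

\begin{lemma}\label{det}
Let $N$ be a scale and let $W$ be a sequence of subspaces whose limit $W_\infty\subset S$ is invariant. Put $k=\dim(W_\infty\cap E)$ for $E\in\cE$. Let $X$ be a sequence of $k$-dimensional subspaces contained in an admissible sequence $G$. Call a word $w$ \emph{safe} if
\[
\lVert\Pi A_w|X\rVert\le R^{-5N}.
\]
For every compact set $Q'\subset\R^d\setminus Z$ there is $\kappa>0$ such that the following holds for most $m$. Let $x_0\in Q'$. Let $g_0,\ldots,g_{l-1}$ be a word in $\supp\mu_m$ with $l\le N$, all of whose prefixes, including the empty one, are safe. Put $x_t=A(0,t)x_0$ and $q_t=\lVert\Pi x_t\rVert$. Then, for $0\le t\le t'\le l$,
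\begin{equation}\label{lip}
q_0\ge\kappa,\qquad q_{t'}\ge\kappa R^{-(t'-t)}q_t,
\end{equation}
and
\begin{equation}\label{err}
\lVert\Pi A(t,t')(x_t-\Pi x_t)\rVert\le\kappa^{-1}\big(\lVert\Pi A(t,t')|W\rVert+R^{-N}\big)q_t.
\end{equation}
\end{lemma}
\begin{proof}
Implied constants depend on $Q'$, but not on $m$, $x_0$, the word or the times. Extend the word to a two-sided sequence in $\supp\mu_m$, with splitting $E_t\oplus F_t$. Write $x_0=y+f$ with $y\in G$ and $f\in F_0$. Both $y$ and $f$ are bounded. Put $G_t=A(0,t)G$ and $X_t=A(0,t)X$, and decompose
\[
x_t=u_t+v_t+f_t,\qquad u_t\in X_t,\quad v_t\in G_t\cap X_t^\perp,\quad f_t=A(0,t)f.
\]
Let $r_t=\lVert v_t\rVert=\dist(A(0,t)y,X_t)$.

By Lemma~\ref{adm} and safety, the unit vectors of $X_t$ are within $R^{-4N}$ of $W$. So, for any choice of $t=t(m)$, the limit of $X_t$ lies in $W_\infty\cap E$, where $E=\lim G_t\in\cE$. As the dimensions agree, it equals $W_\infty\cap E$. This has two consequences. First, $r_0\gtrsim1$, since otherwise a limit of $x_0$ would lie in $W_\infty+F\subset Z$ for some $F\in\cF$. Second, the limit of $v_t/r_t$ is a unit vector in $E$ orthogonal to $W_\infty\cap E$, hence outside $W_\infty$. By uniformity,
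\begin{equation}\label{v}
\lVert\Pi v_t\rVert\gtrsim r_t.
\end{equation}

Next, $A(t,t')$ maps $X_t$ onto $X_{t'}$, so
\begin{equation}\label{r}
r_{t'}\ge\con(A(t,t')|G_t)\,r_t\ge R^{-(t'-t)}r_t.
\end{equation}
Since $G$ is uniformly transverse to $F_0$, we have $\con(A(0,t)|G)\gtrsim\con(A(0,t)|E_0)$. Hence (D3) and~\eqref{r} give
\begin{equation}\label{f}
\lVert f_t\rVert\lesssim\theta^tr_t.
\end{equation}
Moreover, $\lVert u_t\rVert\lesssim R^t$, so $u_t=A(0,t)u$ for some $u\in X$ with $\lVert u\rVert\lesssim R^{2N}$. By safety and the bound $r_t\gtrsim R^{-N}$,
\begin{equation}\label{u}
\lVert\Pi A(t,t')u_t\rVert\lesssim R^{-3N}\lesssim R^{-2N}r_t.
\end{equation}

By~\eqref{v}, \eqref{f} and~\eqref{u} with $t'=t$, the numbers $q_t$ and $r_t$ are comparable for $t\ge t_0$, where $t_0$ is a constant. For $t<t_0$ both are comparable to $1$. Indeed, every limit of $x_t$ lies outside $Z\supset W_\infty$, by Lemma~\ref{inv}. So~\eqref{lip} follows from~\eqref{r}. Finally,
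\[
x_t-\Pi x_t=(I-\Pi)(v_t+f_t)+u_t-\Pi u_t.
\]
The first term lies in $W$ and has norm $\lesssim q_t$. By~\eqref{u}, the images of the other two terms under $\Pi A(t,t')$ have norm $\lesssim R^{-N}q_t$. This proves~\eqref{err}.
\end{proof}

Put $\beta=1/(8d^2)$. For a given $m$, we say that a subspace $W$ \emph{lasts for time $N$} if
\[
\PP_m\big(\lVert\Pi A(0,t)|W\rVert>R^{-6N}\text{ for some }t\le N\big)\le\beta/4.
\]
It then also lasts for every shorter time. By Lemma~\ref{slow}(2), a sequence representing $V(s)$ lasts for time $cs$, for some $c>0$ and most $m$. The following theorem is the core of the argument.

\begin{theorem}\label{ext}
Let $s$ be a good scale and let $W$ represent $V(s)$. Let $N$ be a scale with $s=O(N)$ such that $W$ lasts for time $N$ for most $m$. Then $N$ is regular.
\end{theorem}
\begin{proof}
Put $n=\lfloor\beta N/2\rfloor$. Fix $y_m\to y\notin Z$ and write $x_t=A(0,t)y_m$.

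\textsl{Step 1 -- All subwords are safe with probability at least $1/2$:}
We construct $X$ as in Lemma~\ref{det} such that, for most $m$,
\begin{equation}\label{safe}
\PP_m(\text{all subwords of }g_0,\ldots,g_{n-1}\text{ are safe})\ge1/2.
\end{equation}
Here a subword consists of consecutive letters and may be empty.

Let $N'=\lfloor N/2\rfloor$, and let $\sigma$ be uniform on $\{0,\ldots,N'\}$ and independent of the matrices. The event
\[
\mathcal B=\{\lVert\Pi A(\sigma,b)|W\rVert>R^{-6N}\text{ for some }b\in[\sigma,\sigma+N]\}
\]
has probability at most $\beta/4$. The conditional probabilities $\PP_m(\mathcal B\mid g_t,\ t\ge a)$ form a reverse martingale in $a$. By Doob's inequality, with probability at least $3/4$ they are at most $\beta$ for all $a\in[N',N'+n]$. Fix an outcome of the letters from time $N'$ on for which this holds.

Let $v$ be an independent random word whose length is uniform on $\{0,\ldots,N'\}$. For $a\in[N',N'+n]$, the laws of $v$ and of the word $g_\sigma,\ldots,g_{a-1}$ differ by at most $n/(N'+1)\le\beta$ in total variation. Therefore, for each subword $w$ of $g_{N'},\ldots,g_{N'+n-1}$, the probability over $v$ that
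\[
\lVert\Pi A_wA_v|W\rVert>R^{-6N}
\]
is at most $2\beta$. Among the matrices $A_w$, choose a basis of their span with maximal volume, as in Auerbach's lemma. It has at most $d^2$ elements, and by Cramer's rule every $A_w$ has coordinates of modulus at most $1$ in it. So, with probability at least $1-2\beta d^2=3/4$ over $v$,
\begin{equation}\label{all}
\lVert\Pi A_wA_v|W\rVert\le d^2R^{-6N}\quad\text{for all these subwords $w$.}
\end{equation}
By Fubini's theorem there is a deterministic word $v$ in $\supp\mu_m$ for which~\eqref{all} holds with probability at least $1/2$.

Fix $E\in\cE$. Choose $X'\subset W$ with limit $W_\infty\cap E$, and $j$-planes $G'\supset X'$ with limit $E$. Put $X=A_vX'$ and $G=A_vG'$. By Lemma~\ref{adm}, $G$ is admissible and $\con(A_v|G')\ge R^{-N/2}$. Thus~\eqref{all} and stationarity give~\eqref{safe}.

\textsl{Step 2 -- No growth is lost on safe intervals:}
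We claim that, for every compact $Q'\subset\R^d\setminus Z$ and every $c>0$, the following holds w.h.p.:
\begin{equation}\label{noloss}
\begin{gathered}
\text{if $0\le a\le b\le n$, all prefixes of $g_a,\ldots,g_{b-1}$ are safe,}\\
\text{and $x_a\in\xi Q'$ with $\xi>0$, then $\lVert x_b\rVert\ge e^{-cn}\xi$.}
\end{gathered}
\end{equation}

Let $p$ be given by Lemma~\ref{slow}. Choose $c_1>0$ such that Lemma~\ref{slow}(2) holds with $\eta=p/4$ and $c=c_1$, and such that $R^{-N}\le e^{-c_1s}$ for most $m$. Take $0<\delta<\min\{p^2,c_1/3\}$, let $\rho$ be given by Lemma~\ref{occ}, and put $\ell=\lfloor\sqrt\delta\,s\rfloor$.

We define stopping times $0=\tau_0<\tau_1<\cdots$. Given $\tau_i$, let $z_i=\Pi x_{\tau_i}/\lVert\Pi x_{\tau_i}\rVert$. If $\Pi x_{\tau_i}=0$, let $z_i$ be a fixed unit vector in $W^\perp$. Consider the following conditions at a time $t\ge\tau_i$:
\begin{enumerate}
\item[(a)] $\lVert\Pi A(\tau_i,t)|W\rVert\le e^{-c_1s}$;
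\item[(b)] $\lVert A(\tau_i,t)z_i\rVert\ge e^{-2\delta s}$;
\item[(c)] $A(\tau_i,t')z_i$ is $\rho$-close to $S$ for at most $2\delta s/\gamma$ times $t'\in[\tau_i,t)$.
\end{enumerate}
Let $\tau_{i+1}$ be the first time at which one of them fails, or $\tau_i+\ell$ if that is smaller.

By Lemma~\ref{slow}(1), with conditional probability at least $p$ we have $\lVert A(\tau_i,\tau_i+ps)z_i\rVert>e^{-\delta s}$. On the event of Lemma~\ref{occ}(1) at scale $s$, started at time $\tau_i$, this implies (b) and (c) up to time $\tau_i+ps$. Taking (a) into account, for most $m$ we have $\tau_{i+1}=\tau_i+\ell$ with conditional probability at least $p/2$. Let $J$ be the number of $i$ with $\tau_i<n$. Since $\sum_{i<J}(\tau_{i+1}-\tau_i)\le n+\ell$, we get
\begin{equation}\label{J}
\mathbb E_mJ\le\frac{2(n+\ell)}{p\ell}.
\end{equation}

Now let $a,b,\xi$ be as in~\eqref{noloss}. Then Lemma~\ref{det} applies on $[a,b]$ to the initial vector $x_a/\xi$. Write $q_t=\lVert\Pi x_t\rVert$. We show that, for most $m$,
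\begin{equation}\label{attempt}
q_t\ge e^{-C_2\delta s}q_{\tau_i}\quad\text{whenever}\quad a\le\tau_i\le t\le\min\{\tau_{i+1},b\},
\end{equation}
where $C_2$ depends only on $R$ and $\gamma$. Put $h=\lfloor2\delta s/\gamma\rfloor+2$. If $t-\tau_i\le h$, this follows from~\eqref{lip}. Otherwise (a), (b) and (c) hold up to time $t-1$. By (c) there is $t'\in[t-h,t-1)$ such that $A(\tau_i,t')z_i$ is not $\rho$-close to $S$. Since $W_\infty\subset S$, condition (b) gives $\lVert\Pi A(\tau_i,t')z_i\rVert\ge\frac\rho2e^{-2\delta s}$. By~\eqref{err} and (a),
\[
q_{t'}\ge\Big(\frac\rho2e^{-2\delta s}-2\kappa^{-1}e^{-c_1s}\Big)q_{\tau_i}\ge e^{-3\delta s}q_{\tau_i}.
\]
Applying~\eqref{lip} between $t'$ and $t$ yields~\eqref{attempt}.

The first $\tau_i\ge a$ is at most $a+\ell$. So~\eqref{lip} and~\eqref{attempt} give
\[
\lVert x_b\rVert\ge q_b\ge\kappa^2\xi\exp(-\ell\log R-C_2\delta sJ).
\]
By~\eqref{J} and $s=O(n)$, the expectation of $\ell\log R+C_2\delta sJ$ is at most $C_3\sqrt\delta\,n$, with $C_3$ independent of $\delta$. By Markov's inequality, \eqref{noloss} fails with $\PP$-probability at most $2C_3\sqrt\delta/c$. Letting $\delta\to0$ proves the claim.

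\textsl{Step 3 -- The last unsafe subword:}
Let $b$ be uniform on the integers in $(n/2,n]$ and independent of the matrices. Let $a$ be the largest $t\in[0,b)$ at which an unsafe subword of $g_0,\ldots,g_{b-1}$ begins. If there is none, put $a=-1$.

For $t\ge0$ the event $\{a=t\}$ is determined by $b$ and $g_t,g_{t+1},\ldots$, so it is independent of $x_t$. Let $u(l)$ be the probability that all subwords of a random word of length $l$ are safe. Then $\PP_m(a=t\mid b)=u(b-t-1)-u(b-t)$ for $0\le t<b$. Summing over $t$ and using~\eqref{safe}, and averaging over $b$, we obtain respectively
\begin{equation}\label{spread}
\PP_m(a\ge0\mid b)\le1/2\quad\text{and}\quad\PP_m(a=t)\le2/n\quad\text{for $t\ge0$.}
\end{equation}

Put $\Phi(c)=\PP(\lVert x_b\rVert<e^{-cn})$ and $\Phi_0=\sup_{c>0}\Phi(c)$. Fix $c>0$ and $0<\delta<c/2$, and let $Q$ be given by Lemma~\ref{occ}. We distinguish three cases.

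The first case is that $a\ge0$ and $\lVert x_a\rVert<e^{-\delta n}$. W.h.p., $\lVert x_t\rVert<e^{-\delta n}$ implies $\lVert x_{t'}\rVert<e^{-\delta n/2}$ for all $t\le t'\le n$. Condition on $b$, and use independence and the first bound in~\eqref{spread}. This shows that the first case has $\PP$-probability at most $\Phi(\delta/2)/2\le\Phi_0/2$.

The second case is that $a\ge0$, $\lVert x_a\rVert\ge e^{-\delta n}$ and $x_a/\lVert x_a\rVert\notin Q$. Consider the times $t<n$ with $\lVert x_t\rVert\ge e^{-\delta n}$ and $x_t/\lVert x_t\rVert\notin Q$. Lemma~\ref{occ}(2), applied at the last of them, shows that w.h.p.\ there are at most $3\delta n/\gamma+1$ such times. By independence and the second bound in~\eqref{spread}, this case has $\PP$-probability at most $6\delta/\gamma$.

In the remaining case, either $a=-1$, or $x_a\in\xi Q$ with $\xi\ge e^{-\delta n}$. By Lemma~\ref{inv}, the compact set $KQ\cup\{y\}$ is disjoint from $Z$. Let $Q'$ be a compact neighbourhood of it that is still disjoint from $Z$. For most $m$ we have $y_m\in Q'$. Because the supports converge, we also have $gQ\subset Q'$ for \emph{every} $g\in\supp\mu_m$. Thus $x_{a+1}\in\xi Q'$ for some $\xi\ge e^{-\delta n}$. By the choice of $a$, all prefixes of $g_{a+1},\ldots,g_{b-1}$ are safe. So~\eqref{noloss}, with $c/2$ in place of $c$, gives $\lVert x_b\rVert\ge e^{-cn}$ outside an event of $\PP$-probability zero.

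Altogether $\Phi(c)\le\Phi_0/2+6\delta/\gamma$. Letting $\delta\to0$ and taking the supremum over $c$, we get $\Phi_0=0$. Since $b>n/2$, Lemma~\ref{occ}(1) shows that $n/2$ is regular. By Lemma~\ref{mult}, so is $N$.
\end{proof}

We can now prove the characterisation announced in the introduction.

\begin{theorem}\label{main}
Let $\mu\in\cP$.
\begin{enumerate}
\item If $\supp\mu$ is dominated, then $\lambda_1$ is finite and continuous on a neighbourhood of $\mu$.
\item If $\supp\mu$ is not dominated, then $\mu$ is a limit of measures with $\lambda_1=-\infty$. These may be taken finitely supported if $\mu$ is.
\end{enumerate}
Consequently, $\lambda_1\colon\cP\to[-\infty,\infty)$ is continuous at $\mu$ if and only if $\supp\mu$ is dominated or $\lambda_1(\mu)=-\infty$.
\end{theorem}
\begin{proof}
We start with (1). By Lemma~\ref{open} and (D2), the measures near $\mu$ have dominated support and finite exponent. So it suffices to prove continuity at $\mu$ itself, and we may work in the setting of Section~\ref{sec3}. The ultrafilter was arbitrary and $\lambda_1$ is upper semicontinuous. It is therefore enough to show that $\lim\lambda_1(\mu_m)\ge0$.

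\textsl{Step 1 -- Choice of scales:}
By Lemma~\ref{good}(1), we can choose a good scale $s$ for which $\dim V(s)$ is as small as possible. Let $W$ represent $V(s)$. By the Furstenberg--Kesten theorem there are integers $n^*_m\ge s_m$ such that
\begin{equation}\label{nstar}
\PP_m\Big(\frac1{n_m^*}\log\lVert A(0,n_m^*)\rVert>\lambda_1(\mu_m)+\frac1m\Big)\le\frac1m.
\end{equation}
For $i\in\N$, let $N^i_m$ be the largest $N\le n^*_m$ such that some subspace lasts for time $N$ and has an orthogonal projection within $e^{-s_m/i}$ of that of $W_m$.

The numbers $N^i_m$ are nondecreasing in $i$. Since $W$ itself lasts for time $cs$, we have $s=O(N^i)$. For each $i$, the subspaces realising the maximum form a sequence that represents $V(s)$. By Theorem~\ref{ext} and Lemma~\ref{mult}, the scales $N^i$ and $iN^i$ are regular.

\textsl{Step 2 -- A longer regular scale:}
Let $Q_i$ be the set of unit vectors at distance at least $1/i$ from $Z$. For each $i$, the scale $n=iN^i$ satisfies, for most $m$,
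\[
\PP_m\big(\lVert A(0,n)y\rVert<e^{-n/i}\big)\le1/i\quad\text{for all }y\in Q_i.
\]
Choose $i(m)\to\infty$ such that this holds with $i=i(m)$ for most $m$, and put $s'_m=i(m)N_m^{i(m)}$. Then $s'$ is regular, and $N^i\ll s'$ for every fixed $i$. In particular, $s\ll s'$.

\textsl{Step 3 -- The scale $n^*$ is regular:}
By Lemma~\ref{good}(2), $s'$ is good. Let $W'$ represent $V(s')$. By Lemma~\ref{good}(3), $W'$ represents a subspace of $V(s)$ at scale $s$. By the minimality of $\dim V(s)$, it represents all of $V(s)$. Hence there is $i$ such that the projections onto $W'$ and $W$ are within $e^{-s/i}$ for most $m$.

But $W'$ lasts for time $c's'$ for some $c'>0$, and so $N^i\ge\min\{n^*,\lfloor c's'\rfloor\}$. Since $N^i\ll s'$, we must have $N^i=n^*$ for most $m$. Thus $n^*$ is regular. As $Z\ne\R^d$, we conclude that $\lVert A(0,n^*)\rVert\ge e^{-cn^*}$ w.h.p.\ for every $c>0$. Together with~\eqref{nstar}, this gives $\lim\lambda_1(\mu_m)\ge0$ and proves (1).

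\textsl{Step 4 -- Measures whose support is not dominated:}
By Theorem~\ref{dich}, for each $\epsilon\in(0,1)$ there is a finite word in $(\supp\mu)_\epsilon$ whose product is zero. Let $\nu_\epsilon$ be the uniform measure on its letters, and put $\mu_\epsilon=(1-\epsilon)\mu+\epsilon\nu_\epsilon$. Then $\mu_\epsilon\to\mu$ in $\cP$ as $\epsilon\to0$. The word occurs almost surely in a sequence drawn from $\mu_\epsilon$, so $\lambda_1(\mu_\epsilon)=-\infty$. This proves (2).

The last assertion follows, because an upper semicontinuous function is continuous wherever it equals $-\infty$.
\end{proof}

\section{Cocycles of constant rank}
Since $\lambda_1(\mu)+\cdots+\lambda_i(\mu)$ is the top exponent of the image of $\mu$ under $g\mapsto\wedge^ig$, Theorem~\ref{main} also characterises the continuity points of this sum in one direction: the sum is continuous at $\mu$ whenever $\wedge^i(\supp\mu)$ is dominated. We close with a class of measures for which this gives the whole spectrum.

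\begin{theorem}\label{rank}
Let $\mu\in\cP$ and $1\le k\le d$. Assume that $g$ and $gh$ have rank $k$ for all $g,h\in\supp\mu$. Then all the exponents $\lambda_1,\ldots,\lambda_d\colon\cP\to[-\infty,\infty)$ are continuous at $\mu$.
\end{theorem}
\begin{proof}
The spaces $E_t=\im g_{t-1}$ and $F_t=\ker g_t$ are complementary and satisfy (D1) and (D3). They satisfy (D2) by compactness. So $\supp\mu$ is $k$-dominated.

For $i\le k$, the set $\wedge^i(\supp\mu)$ satisfies the same hypothesis with $\binom ki$ in place of $k$, and is therefore dominated as well. By Theorem~\ref{main}, the sums $\lambda_1+\cdots+\lambda_i$ with $i\le k$ are finite and continuous at $\mu$.

For $i>k$ this sum equals $-\infty$ at $\mu$ and is upper semicontinuous. Since $\lambda_i\le(\lambda_1+\cdots+\lambda_i)/i$, the exponent $\lambda_i$ is continuous at $\mu$ too.
\end{proof}

For $k=d$ we recover Theorem~\ref{tAEV}. For finitely supported $\mu$, Theorem~\ref{rank} removes the irreducibility assumption from the continuity theorem of Duarte and Freijo~\cite{DF}, and it also allows perturbations that raise the rank. In general, domination does not pass to exterior powers. We do not know whether $\lambda_2,\ldots,\lambda_j$ are continuous at every measure whose support is $j$-dominated.

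\end{document}
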